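\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ddc}{dd^c}
\newcommand{\dc}{d^c}
\newcommand{\dbar}{\overline\partial}
\newcommand{\ov}{\overline}
\newcommand{\wi}{\widetilde}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cc}{\mathscr{C}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\br}{\boldsymbol{r}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bq}{\boldsymbol{q}}

\title[Second order asymptotics of Fekete points]
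{On the second order asymptotics of Fekete points for ample line bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be an ample line bundle on a projective manifold of dimension $n$. We prove that, in the bulk, the Fekete points of $L^p$ are distributed according to the first two terms of the Bergman kernel expansion. For a positive metric, the exact speed of equidistribution on smooth test functions is therefore $1/p$, unless the scalar curvature is constant. We also show that the logarithm of the maximal Vandermonde determinant has a universal term of order $p^n$. Both results extend to $\beta$-ensembles. For these, we obtain a central limit theorem in all dimensions, at and above the determinantal temperature.
\end{abstract}

\maketitle

\noindent
{\bf Classification AMS 2020}: 32U15 (32L05, 32A25, 60G55).

\section{Introduction}

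Let $X$ be a connected projective manifold of dimension $n$ carrying an ample line bundle $L$. Choose a smooth metric $h_0$ on $L$ with positive first Chern form $\theta$. By a {\it weight}, we mean a lower semi-continuous function $\phi:X\to\,]-\infty,+\infty]$. It defines the metric $e^{-2\phi}h_0$, and we write $|\cdot|_{p\phi}$ for the induced norms on $L^p$ and on its exterior tensor powers. A weighted compact set is obtained by taking $\phi=+\infty$ outside this set. Weighted polynomials on $\C^n$ correspond to $X=\mathbb P^n$ and $L=\mathcal O(1)$.

Let $s_1,\ldots,s_N$ be a basis of $H^0(X,L^p)$, with $N=N_p$, and consider the Vandermonde determinant
$$\Psi(x_1,\ldots,x_N):=\det\big(s_i(x_j)\big).$$
A {\it Fekete configuration} of order $p$ is a point of $X^N$ where $|\Psi|_{p\phi}$ is maximal. The associated {\it Fekete measure} is $\mu_p:=N^{-1}\sum\delta_{x_i}$.

For non-pluripolar compact sets with continuous weights, Berman, Boucksom and Witt Nystr\"om proved that $\mu_p$ tends to the equilibrium measure $\mu_{\rm eq}$, see \cite{BB,BBW}. The speed of this convergence has been studied by several authors. For smooth positive metrics, Lev and Ortega-Cerd\`a \cite{LO} showed that the Wasserstein distance between $\mu_p$ and $\mu_{\rm eq}$ is of order $p^{-1/2}$. Dinh, Ma and Nguy\^en \cite{DMN1} obtained polynomial speeds for a large class of weighted compact sets, and this problem is among the motivations of their uniform estimates for Bergman kernels \cite{DMN2}. See also \cite{Vu,Wu}. The lower bound $p^{-1/2}$ only expresses that $\mu_p$ is discrete, and it is reached by test functions depending on $p$. Our purpose is to find the actual asymptotic behavior of $\mu_p-\mu_{\rm eq}$ on a fixed test function.

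Put $\dc:=\frac{\sqrt{-1}}{2\pi}(\dbar-\partial)$. Let $\phi_{\rm eq}$ be the supremum of the $\theta$-p.s.h.\ functions which are $\leq\phi$. The {\it bulk} $\Omega$ is the largest open set on which $\phi$ is smooth, $\phi_{\rm eq}=\phi$, and the form
$$\omega:=\theta+\ddc\phi$$
is K\"ahler. We say that $\phi$ is {\it positive} if it is smooth and $\omega$ is K\"ahler on all of $X$. In this case $\Omega=X$. Denote by $\br$ the scalar curvature of the Riemannian metric $\omega(\cdot,J\cdot)$ on $\Omega$. If $\omega=\ddc\varphi$ in a chart, then
$$\frac{\br}{8\pi}\,\frac{\omega^n}{n!}=-\frac14\,\ddc\log\det(\varphi_{j\ov k})\wedge\frac{\omega^{n-1}}{(n-1)!}\cdot$$

For a positive weight, let $P_p(x,y)$ be the Bergman kernel of $H^0(X,L^p)$ with respect to $|\cdot|_{p\phi}$ and $\omega^n/n!$. By the work of Tian, Catlin, Zelditch and Lu \cite{Tian,Catlin,Zelditch,Lu}, we have
\begin{equation}\label{e:TCZ}
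P_p(x,x)=p^n+\frac{\br(x)}{8\pi}\,p^{n-1}+O(p^{n-2}).
\end{equation}
Our main result says that Fekete points follow both terms of this expansion. No regularity of the weight is required outside the bulk.

\begin{theorem}\label{t:main}
There is $\eta>0$, depending only on $n$, with the following property. Let $\phi$ be a weight and $\Lambda$ a compact subset of its bulk. Then there are $c>0$ and $k\in\mathbb N$ such that
\begin{equation}\label{e:main}
\Big|\sum_{i=1}^N u(x_i)-\int u\,\Big(p^n+\frac{\br}{8\pi}\,p^{n-1}\Big)\frac{\omega^n}{n!}\Big|\leq c\,\|u\|_{\Cc^k}\,p^{n-1-\eta}
\end{equation}
for every Fekete configuration $(x_1,\ldots,x_N)$ of order $p\geq1$ and every smooth function $u$ with support in $\Lambda$.
\end{theorem}

For a positive weight, $\mu_{\rm eq}$ is the probability measure proportional to $\omega^n$. Dividing the expansion for $u$ by the one for the function $1$, we get the following.

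\begin{corollary}\label{c:csck}
Let $\phi$ be positive and let $\ov\br$ be the mean value of $\br$ with respect to $\mu_{\rm eq}$. Then, in the sense of distributions,
$$\lim_{p\to\infty}p\,(\mu_p-\mu_{\rm eq})=\frac1{8\pi}(\br-\ov\br)\,\mu_{\rm eq}.$$
In particular, $\langle\mu_p-\mu_{\rm eq},u\rangle=o(1/p)$ for all smooth $u$ if and only if $\omega$ has constant scalar curvature.
\end{corollary}

The proof goes through the asymptotics of the maximal determinant itself. Note that $|\Psi|^2_{p\phi}=\det(P_p(x_i,x_j))$ when the basis is orthonormal.

\begin{theorem}\label{t:det}
There are constants $c_n\in[-1,0[$ and $\eta>0$, depending only on $n$, such that for every $X$, $L$ and every positive weight
$$\frac1N\log\max_{X^N}\det\big(P_p(x_i,x_j)\big)=n\log p+c_n+O(p^{-\eta}).$$
\end{theorem}

Consider now a positive weight, a smooth volume form $dV=e^{-f}\omega^n/n!$ and a number $0<\beta<\infty$. The {\it $\beta$-ensemble} is the probability measure on $X^N$ proportional to $|\Psi|_{p\phi}^{2\beta}\,dV^{\otimes N}$, see \cite{Berman1,DN}. It is determinantal for $\beta=1$ (our $2\beta$ is often called $\beta$). For a real smooth function $u$, set $\bu:=\sum_i u(x_i)$ and
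\begin{align*}
m_p(u)&:=\int u\,\Big(p^n+\frac{\br}{8\pi}\,p^{n-1}\Big)\frac{\omega^n}{n!}+\frac{p^{n-1}}{2\beta}\int u\,\ddc f\wedge\frac{\omega^{n-1}}{(n-1)!},\\
\Sigma(u)&:=\frac1{2\beta}\int du\wedge\dc u\wedge\frac{\omega^{n-1}}{(n-1)!}\cdot
\end{align*}

\begin{theorem}\label{t:beta}
There is $\eta>0$, depending only on $n$ and $\beta$, such that uniformly for $\lambda$ in a bounded real interval
\begin{equation}\label{e:szego}
\log\E\,e^{\lambda\bu}=\lambda\,m_p(u)+\frac{\lambda^2}2\,\Sigma(u)\,p^{n-1}+O\big(|\lambda|\,p^{n-1-\eta}\big).
\end{equation}
If $\beta\leq1$, or if $n=1$, then $p^{-(n-1)/2}(\bu-\E\bu)$ converges in law to the centered Gaussian variable of variance $\Sigma(u)$.
\end{theorem}

The closest earlier results concern dimension one, where $\log|\Psi|$ is a Coulomb energy. In the plane, the term of order $N$ in the minimal energy was found by Sandier and Serfaty \cite{SS}, and the one in the free energy by Lebl\'e and Serfaty \cite{LS1}. The minimal energy on the sphere was treated by B\'etermin and Sandier \cite{BS}. The correction to the density was predicted by Zabrodin and Wiegmann \cite{ZW}. It was proved in the plane, together with the central limit theorem, by Lebl\'e and Serfaty \cite{LS2}, who also treat minimizers, and by Bauerschmidt, Bourgade, Nikula and Yau \cite{BBNY}. These works use in an essential way that the points interact by pairs, which is false for $n\geq2$. In higher dimension, the central limit theorem for $\beta=1$ is due to Berman \cite{Berman2}. To our knowledge, for $n\geq2$, Theorems \ref{t:main} and \ref{t:det}, and Theorem \ref{t:beta} with $\beta\neq1$, are new even on $\mathbb P^n$.

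As in \cite{BBW,DMN1,LS2,BBNY}, we perturb the weight and differentiate an asymptotic formula for $F(t):=\log\max|\Psi|^2_{p(\phi+tu)}$. Two ingredients allow us to reach the second order. First, we let the number of points vary. The resulting maximum is an almost additive function of the region containing the points, so it can be computed in the Bargmann--Fock model, in the manner of a thermodynamic limit. This gives $F$ up to $o(p^n)$. The convexity of $F$ would then only give the speed $o(p^{-1/2})$. The second ingredient is a lower bound for $F''$, due to the pluriharmonicity of $\log|\Psi|$, which matches exactly the second derivative of the leading term of $F$.

In Section \ref{s:loc}, we localize the determinants and prove Theorem \ref{t:det}, together with its version for finite $\beta$. Theorem \ref{t:main} is proved in Section \ref{s:fekete} and Theorem \ref{t:beta} in Section \ref{s:beta}. The integer $p$ is always assumed to be large, and $c$ denotes positive constants whose value may vary.

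\section{Localization of the determinants}\label{s:loc}

In this section, $\phi$ is positive and distances are measured with $\omega$. A family of positive weights is called {\it bounded} if it is bounded in each $\Cc^k$-norm and satisfies $\omega\geq\zeta\theta$ for a fixed $\zeta>0$. All estimates below are uniform on bounded families. Put
$$\nu:=p^n\omega^n/n!,\qquad B(x,y):=p^{-n}P_p(x,y).$$
Thus $B$ is the reproducing kernel of $H^0(X,L^p)$ in $L^2(\nu)$, and $N=\nu(X)+O(p^{n-1})$. We choose, measurably, a unit vector in each fiber of $(L,h_0)$, and we regard the value $s(x)$ of a section as a complex number of modulus $|s(x)|_{p\phi}$. Kernels then become functions. The determinants we consider do not depend on this choice.

Let us recall the properties of $B$ that we need besides \eqref{e:TCZ}. Given $x_0\in X$ and a unitary identification $T_{x_0}X\simeq\C^n$, set $\iota(Z):=\exp_{x_0}(Z/\sqrt p)$ and choose the unit vectors by radial parallel transport. The Bargmann--Fock kernel on $\C^n$ is
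$$\mP(Z,Z'):=\exp\Big(-\frac\pi2\big(|Z|^2+|Z'|^2-2Z\cdot\ov{Z'}\big)\Big).$$
By \cite{DLM} and \cite[Prop.~4.1.5, Th.~4.2.1]{MM}, there is $M$ depending only on $n$ such that
\begin{equation}\label{e:near}
\big|B(\iota(Z),\iota(Z'))-\mP(Z,Z')\big|\leq c\,p^{-1/2}(1+|Z|+|Z'|)^M\quad\text{for }|Z|,|Z'|\leq p^{1/4},
\end{equation}
and for every $b>0$
\begin{equation}\label{e:far}
B(x,y)=O(p^{-\infty})\quad\text{for }\dist(x,y)\geq p^{b-1/2}.
\end{equation}
Moreover, if a smooth section $s$ of $L^p$ is holomorphic on a ball of center $x$ and fixed radius $\epsilon$, then
\begin{equation}\label{e:repro}
s(x)=\int_X B(x,y)s(y)\,d\nu(y)+O(p^{-\infty})\|s\|_{L^2(\nu)}.
\end{equation}
Indeed, let $D_p:=\sqrt2(\dbar+\dbar^*)$. By \cite[Prop.~4.1.5]{MM} or \cite[Prop.~2.1]{DMN2}, the Bergman projection differs by a kernel of size $O(p^{-\infty})$ from an average of the operators $e^{\sqrt{-1}vD_p}$ with $|v|<\epsilon$. Since $D_ps=0$ on the ball, these operators do not change $s(x)$, by finite propagation speed. The constants in \eqref{e:TCZ} and \eqref{e:near}--\eqref{e:repro} depend only on $\zeta$ and on finitely many derivatives of $\phi$, see \cite{DLM,MM}, and \cite{DMN2} for explicit bounds of this kind.

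By a {\it kernel} on a set, we mean a function $K(x,y)=\langle e_y,e_x\rangle$, where the $e_x$ are vectors of a Hilbert space. Its {\it rank} is the dimension of their span. For a configuration $S=(x_1,\ldots,x_m)$, put $|S|:=m$ and $D(S):=\det(K(x_i,x_j))$, with $D(\varnothing):=1$. We have
\begin{equation}\label{e:base}
D(S,x)=D(S)\,\dist\big(e_x,\C e_{x_1}+\cdots+\C e_{x_m}\big)^2.
\end{equation}
This implies Fischer's inequality $D(S,S')\leq D(S)D(S')$.

Fix $0<\beta\leq\infty$ and put $\kappa:=\min(1,\beta)$. Only $\beta=\infty$, with $1/\beta=0$, is needed for Fekete points. Given a large parameter $z$, define for a set $A$
$$\Phi(A):=\log\sup_{m\geq0}\ \sup_{S\in A^m}z^mD(S)\qquad\text{if }\beta=\infty.$$
If $\beta<\infty$, sets and kernels are assumed to be measurable and we define
$$\Phi(A):=\frac1\beta\log\sum_{m\geq0}\frac1{m!}\int_{A^m}\big(z^mD(S)\big)^\beta d\nu^{\otimes m}(S).$$
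We write $\Phi_m(A)$ for the same quantity when only configurations with at most $m$ points are used. In the next lemma, $\nu$ can be any finite positive measure.

\begin{lemma}\label{l:Phi}
The following properties hold for $z$ larger than a constant depending on $\beta$.

{\rm (a)} $\Phi$ is non-negative and increasing. For disjoint sets, $\Phi(A\cup A')\leq\Phi(A)+\Phi(A')$, with equality if $K=0$ on $A\times A'$.

{\rm (b)} Assume that $K(x,x)\leq2$ on $A$, and that $A$ is a union of $J\geq\nu(A)$ subsets such that $\dist(e_x,\C e_y)^2\leq1/(2z)$ whenever $x,y$ lie in the same subset. Then $\Phi(A)\leq Jz$, and $\Phi(A)\leq\Phi_m(A)+1/\beta$ for $m\geq Jz$.

{\rm (c)} Let $\Phi'$ be associated with a kernel $K'$ such that $|K-K'|\leq\tau$ on $A\times A$. Then
$$\Phi_m(A)\leq\Phi'(A)+m\varepsilon+\beta^{-1}\varepsilon^\kappa\nu(A),\qquad\text{where }\varepsilon:=mz\tau.$$
\end{lemma}

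\begin{proof}
Property (a) follows from $D(\varnothing)=1$ and Fischer's inequality.

For (b), a configuration $S$ of $j$ points in one of the subsets satisfies $z^jD(S)\leq4z\,2^{-j}$, by \eqref{e:base}. Hence every configuration in $A$ satisfies
$$z^{|S|}D(S)\leq(4z)^J2^{-|S|}.$$
Assume that $z\log2\geq\log(4z)+1/\beta$. Then $\Phi(A)\leq J\log(4z)+\nu(A)/\beta\leq Jz$. Moreover, the configurations with more than $m\geq Jz$ points contribute at most $1$ to the supremum, or to the sum. Since the empty configuration contributes $1$, we get (b).

For (c), let $|S|\leq m$. The Gram matrices $G,G'$ of $S$ for the two kernels satisfy $G\leq G'+m\tau\,{\rm Id}$. Expanding $\det(zG'+\varepsilon\,{\rm Id})$ in principal minors gives
\begin{equation}\label{e:minors}
z^{|S|}D(S)\leq\sum_{T\subset S}\varepsilon^{|S|-|T|}z^{|T|}D'(T).
\end{equation}
The coefficients $\varepsilon^{|S|-|T|}$ have sum at most $e^{m\varepsilon}$. This proves (c) for $\beta=\infty$. For finite $\beta$, we use Jensen's inequality if $\beta\geq1$ and the subadditivity of $t^\beta$ if $\beta<1$, and obtain
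$$\big(z^{|S|}D(S)\big)^\beta\leq e^{\beta m\varepsilon}\sum_{T\subset S}\varepsilon^{\kappa(|S|-|T|)}\big(z^{|T|}D'(T)\big)^\beta.$$
When we integrate and sum over $S$, the points of $S\setminus T$ produce the factor $\exp(\varepsilon^\kappa\nu(A))$. The result follows.
\end{proof}

From now on, we set
$$\ell:=z^{n+3},\qquad Q:=[-\ell/2,\ell/2]^{2n}\subset\C^n.$$
Let $U$ be either $X$ or a fixed open subset of $X$ with smooth boundary.

\begin{lemma}\label{l:cubes}
Assume that $\ell\leq p^{1/8}$. There are subsets $Q_1,\ldots,Q_I$ of $U$, each of the form $\iota(Q)$, such that $Q_1,\ldots,Q_I$ and $X\setminus U$ are at mutual distances at least $zp^{-1/2}$, and the $p^{-1/2}$-neighborhood of $A_0:=U\setminus\bigcup Q_i$ has $\nu$-measure $O(p^nz/\ell)$.
\end{lemma}

\begin{proof}
Cut $U$ along finitely many fixed smooth hypersurfaces into pieces which are relatively compact in holomorphic charts. In each piece, keep the cubes of a coordinate grid of mesh $p^{-1/4}$ which are contained in it. On each such cube, make a $\C$-linear change of coordinates so that $\omega$ is standard at the center. Then keep the cells of the new coordinate grid of mesh $(\ell+4z)p^{-1/2}$ which are contained in the cube. The volume lost in these two steps is $O(\ell p^{-1/4})=O(1/\ell)$.

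On each cell, the metric is Euclidean up to a factor $1+O(p^{-1/4})$. Take for $x_0$ the center of the cell, with a unitary frame which is $O(p^{-1/4})$-close to the coordinate frame. Then $\iota(Z)=x_0+p^{-1/2}Z+o(p^{-1/2})$ for $|Z|=O(\ell)$. So $\iota(Q)$ lies between the cubes of center $x_0$ and sides $(\ell\pm1)p^{-1/2}$. Both assertions follow.
\end{proof}

Let $\Phi^\mP$ be the function associated with the kernel $\mP$ and the Lebesgue measure. The number
$$\gamma(z):=\ell^{-2n}\Phi^\mP(Q)-\log z$$
depends only on $n$, $\beta$ and $z$.

\begin{proposition}\label{p:loc}
There is $0<a<1/2$, depending only on $n$ and $\beta$, with the following property. Let $K$ be a kernel on $X$ of rank at most $N$, depending on $p$, such that
\begin{equation}\label{e:standard}
K=B+O(p^{-\infty})\ \text{ on }U\times U,\qquad|K|\leq|B|+O(p^{-\infty})\ \text{ on }X\times U.
\end{equation}
Then for $p^{a/2}\leq z\leq p^a$ we have
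$$\Phi(X)=\Phi(X\setminus U)+\nu(U)\big(\log z+\gamma(z)\big)+O(p^n/z).$$
\end{proposition}

\begin{proof}
Take $a$ small enough for Lemma \ref{l:cubes} to apply. Let $x,y\in U$ with $\dist(x,y)\leq(8pz)^{-1/2}$. By \eqref{e:near} and \eqref{e:standard}, we have $K(x,x)\leq2$ and
$$\dist(e_x,\C e_y)^2=K(x,x)-\frac{|K(x,y)|^2}{K(y,y)}=1-e^{-\pi p\dist(x,y)^2}+O(p^{-1/2})\leq\frac1{2z}\cdot$$
So Lemma \ref{l:Phi}(b) applies to $A_0$ with $J=O(p^nz^{n+1}/\ell)$. It also applies to each $Q_i$, and to $Q$ with the kernel $\mP$, with $J=O(z^n\ell^{2n})$. In particular,
\begin{equation}\label{e:crude}
\Phi(A_0)=O(p^n/z),\qquad\Phi^\mP(Q)=O(z^{n+1}\ell^{2n}).
\end{equation}

On $X\setminus A_0$, consider the kernel which is equal to $K(x,y)$ when $x,y$ belong to the same set among $X\setminus U,Q_1,\ldots,Q_I$, and to $0$ otherwise. It differs from $K$ by $O(p^{-\infty})$, thanks to \eqref{e:far} and \eqref{e:standard}. Its determinants vanish on configurations of more than $(I+1)N=O(p^{2n})$ points. Hence Lemma \ref{l:Phi}(a) and (c) give
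$$\Phi(X\setminus U)+\sum\Phi(Q_i)\leq\Phi(X)+O(p^{-\infty}).$$
On the other hand, $\Phi(X)\leq\Phi(X\setminus U)+\sum\Phi(Q_i)+\Phi(A_0)$. Therefore
\begin{equation}\label{e:additive}
\Phi(X)=\Phi(X\setminus U)+\sum\Phi(Q_i)+O(p^n/z).
\end{equation}

Next, identify $Q_i$ with $Q$ using $\iota$. The kernels $K$ and $\mP$ differ by $\tau=O(p^{-1/2}\ell^M)$, and the density of $\nu$ with respect to the Lebesgue measure is $1+O(p^{-1/2}\ell)$. By Lemma \ref{l:Phi}(b), for both kernels we can use only configurations of at most $m=O(z^{n+1}\ell^{2n})$ points, with a bounded error. Changing the measure then modifies $\Phi_m$ by $O(mp^{-1/2}\ell)$. This quantity, and the errors in Lemma \ref{l:Phi}(c), are bounded by a fixed power of $z$ times $p^{-\kappa/2}$. So they are bounded if $a$ is small enough. Applying Lemma \ref{l:Phi}(c) in both directions, we get
$$\Phi(Q_i)=\Phi^\mP(Q)+O(1).$$
Finally, $I\ell^{2n}=\nu(U)+O(p^nz/\ell)$ by Lemma \ref{l:cubes}. With \eqref{e:crude}, this gives
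$$\sum\Phi(Q_i)=\nu(U)\,\ell^{-2n}\Phi^\mP(Q)+O(p^n/z).$$
We conclude using \eqref{e:additive}.
\end{proof}

We now return to configurations of exactly $N$ points. Define
$$\Theta:=\log\sup_{X^N}D\quad\text{if }\beta=\infty,\qquad\Theta:=\frac1\beta\log\Big(\frac1{N!}\int_{X^N}D^\beta d\nu^{\otimes N}\Big)\quad\text{if }\beta<\infty.$$

\begin{lemma}\label{l:complete}
Let $K$ be the reproducing kernel of an $N$-dimensional space of functions on $X$, for the scalar product of $L^2(\varrho)$, where $\varrho$ is a positive measure of mass $O(p^n)$. If $\beta<\infty$, assume that $K=B$ and $\varrho=\nu$. Then
$$0\leq\Phi(X)-N\log z-\Theta\leq c\,p^nz^{-\kappa}.$$
\end{lemma}

\begin{proof}
The first inequality is clear. For the second, we add points one at a time, as for Leja sequences. Let $|S|=N-j$ with $j\geq1$ and $D(S)>0$. By \eqref{e:base}, $d(x):=D(S,x)/D(S)$ is the diagonal of the reproducing kernel of the $j$-dimensional subspace of functions vanishing on $S$. Thus $\int d\,d\varrho=j$, and $d(x)\geq j/\varrho(X)$ for some $x$. For $\beta=\infty$, we deduce by induction that
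\begin{equation}\label{e:leja}
z^{N-j}D(S)\leq\frac{(\varrho(X)/z)^j}{j!}\,z^Ne^\Theta\leq e^{\varrho(X)/z}z^Ne^\Theta,
\end{equation}
which is the desired estimate.

Let $\beta<\infty$ and $b:=\max(1,\beta)=\beta/\kappa$. We have $\int d^\beta d\nu\geq c^{-1}N(j/N)^b$. This follows from Jensen's inequality if $\beta\geq1$ and from $d\leq2$ if $\beta<1$. So the numbers $\mathcal Z_m:=\frac1{m!}\int D^\beta d\nu^{\otimes m}$ satisfy $\mathcal Z_{N-j}\leq(cN/j)^b\mathcal Z_{N-j+1}$. Hence
$$e^{\beta\Phi(X)}=\sum_{j=0}^Nz^{\beta(N-j)}\mathcal Z_{N-j}\leq z^{\beta N}\mathcal Z_N\sum_{j\geq0}\Big(\frac{(cNz^{-\kappa})^j}{j!}\Big)^b\leq z^{\beta N}\mathcal Z_N\,e^{bcNz^{-\kappa}}.$$
The lemma follows.
\end{proof}

\begin{theorem}\label{t:free}
For $0<\beta\leq\infty$, there is a real number $c_{n,\beta}$, depending only on $n$ and $\beta$, such that for $K=B$
$$\Theta=c_{n,\beta}N+O(p^{n-a\kappa}),$$
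uniformly on bounded families of positive weights.
\end{theorem}

\begin{proof}
Proposition \ref{p:loc} with $U=X$ and Lemma \ref{l:complete} give
\begin{equation}\label{e:Theta}
\Theta=\nu(X)\gamma(z)+O(p^nz^{-\kappa})\qquad\text{for }p^{a/2}\leq z\leq p^a.
\end{equation}
The left hand side does not depend on $z$. Given a large $z$ and $z\leq z'\leq2z$, we can apply \eqref{e:Theta} to both $z$ and $z'$ with $p=\lfloor z^{2/a}\rfloor$. We get $\gamma(z')-\gamma(z)=O(z^{-\kappa})$. So $\gamma$ has a finite limit $c_{n,\beta}$ at infinity, and $\gamma(z)=c_{n,\beta}+O(z^{-\kappa})$. It remains to take $z=p^a$ in \eqref{e:Theta}.
\end{proof}

\noindent
{\bf End of the proof of Theorem \ref{t:det}.}
The expansion is Theorem \ref{t:free} with $c_n:=c_{n,\infty}$. The first inequality in \eqref{e:leja}, for $S=\varnothing$, gives $e^\Theta\geq N!/\nu(X)^N$. Hence $c_n\geq-1$.

For a suitable constant $C$, we can divide $X$ into at most $N/2$ sets of diameter at most $Cp^{-1/2}$. Every configuration of $N$ points then contains at least $N/4$ disjoint pairs, each lying in one of these sets. By \eqref{e:near}, such a pair has determinant at most $1-e^{-\pi C^2}+o(1)$, while a single point has determinant $1+o(1)$. Fischer's inequality gives $c_n\leq\frac14\log(1-e^{-\pi C^2})<0$.
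\hfill$\square$

\section{Asymptotic expansion of the Fekete measures}\label{s:fekete}

In this section, $\beta=\infty$, the weight $\phi$ is arbitrary, and $\Lambda\neq\varnothing$ is a compact subset of its bulk $\Omega$. Fix open sets $\Lambda\subset U\Subset U'\Subset\Omega$ such that $U$ has smooth boundary. If $\Omega=X$, we take $U=U'=X$ and $\wi\phi=\phi$ in what follows.

\begin{lemma}\label{l:minorant}
There is a positive weight $\wi\phi$ such that $\wi\phi\leq\phi$ on $X$ and $\wi\phi=\phi$ near $\ov{U'}$.
\end{lemma}

\begin{proof}
Let $0\leq\chi\leq1$ be a smooth function with compact support in $\Omega$, equal to $1$ near $\ov{U'}$. Let $\Lambda'\subset\Omega$ be a compact neighborhood of $\supp\chi$. Fix $\epsilon>0$ such that $\psi_0:=\phi-8\epsilon(1-\chi)$ is strictly $\theta$-p.s.h.\ on $\Omega$.

For $x\in\Lambda'$, there is a $\theta$-p.s.h.\ function $\psi\leq\phi$ with $\psi(x)>\phi(x)-\epsilon$. It is a decreasing limit of smooth $\theta$-p.s.h.\ functions \cite{BK}. As $\phi$ is lower semi-continuous and $X$ is compact, these functions are eventually smaller than $\phi+\epsilon/2$. Multiplying by a constant slightly less than $1$ makes them positive weights. By compactness of $\Lambda'$, we obtain positive weights $\psi_1,\ldots,\psi_m$ such that $\max_{j\geq1}\psi_j<\phi+\epsilon$ on $X$ and $\max_{j\geq1}\psi_j>\phi-\epsilon$ on $\Lambda'$.

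Let $\wi\phi$ be the regularized maximum, with parameter $\epsilon$, of $\psi_0,\psi_1-4\epsilon,\ldots,\psi_m-4\epsilon$, where $\psi_0$ is omitted outside $\Lambda'$. Recall that it exceeds the maximum by at most $\epsilon$, and that it does not involve a function lying $2\epsilon$ below another one \cite[Lemma I.5.18]{Demailly2}. So $\psi_0$ plays no role on $\Lambda'\setminus\supp\chi$, and $\wi\phi$ is a positive weight. At the points of $\Lambda'$ where $\psi_0\geq\phi-\epsilon$, we have $\wi\phi=\psi_0$. At all other points the maximum is at most $\phi-\epsilon$. The lemma follows.
\end{proof}

Let $\mathscr D$ be the Fr\'echet space of real smooth functions with support in $\Lambda$. We call $\mathscr V\subset\mathscr D$ {\it admissible} if $\wi\phi+\mathscr V$ is a bounded family of positive weights. Let $v$ run over an admissible set and $u$ over a bounded subset of $\mathscr D$. There is $t_0>0$ such that the functions $v+tu$, with $|t|\leq t_0$, still form an admissible set. All estimates below are uniform in $v$, $u$ and $t$, unless otherwise stated. Put
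$$\phi_t:=\phi+v+tu,\qquad\wi\phi_t:=\wi\phi+v+tu.$$
Let $\omega_t,\br_t,\nu_t,B_t$ be the objects associated with $\wi\phi_t$. The basis $(s_i)$ being independent of $t$, define
$$\sigma_t:=\Big(1+\frac{\br_t}{8\pi p}\Big)\nu_t,\qquad E(t):=-2p\int_0^t\langle\sigma_{t'},u\rangle\,dt',\qquad F(t):=\log\max_{X^N}|\Psi|^2_{p\phi_t}.$$

In order to apply Section \ref{s:loc}, we need a scalar product adapted to $\phi_t$. The value of a section $s$ at $x$ is now regarded as a number of modulus $|s(x)|_{p\phi_t}$. Consider the linear forms $s\mapsto s(y)$ with $y\in X\setminus U'$. They do not depend on $v$, $u$ or $t$. Among them, choose a basis of their span whose determinant has maximal modulus. This is possible by semi-continuity. By Cramer's rule, we obtain a set $Y\subset X\setminus U'$ of at most $N$ points such that
\begin{equation}\label{e:Y}
\sup_{X\setminus U'}|s|_{p\phi_t}\leq\sum_{y\in Y}|s(y)|_{p\phi_t}\qquad\text{for }s\in H^0(X,L^p).
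\end{equation}
Define
$$\varrho_t:=\nu_t|_{U'}+\sum_{y\in Y}\delta_y,\qquad\|s\|_t^2:=\int|s|^2_{p\phi_t}\,d\varrho_t.$$
The mass of $\varrho_t$ is $O(p^n)$. Let $K_t$ be the reproducing kernel of $H^0(X,L^p)$ for this norm.

\begin{lemma}\label{l:kernel}
The kernels $K_t$ and $B_t$ satisfy \eqref{e:standard}.
\end{lemma}

\begin{proof}
We first observe that
\begin{equation}\label{e:BM}
\sup_X|s|^2_{p\phi_t}\leq c\,p^n\|s\|_t^2\qquad\text{for }s\in H^0(X,L^p).
\end{equation}
Outside $U'$, this follows from \eqref{e:Y}. For $x\in U'$, the sub-mean value inequality bounds $|s(x)|^2_{p\phi_t}$ by a constant times the $\nu_t$-integral of $|s|^2_{p\phi_t}$ on the ball of center $x$ and radius $p^{-1/2}$. The part of this ball outside $U'$ is handled by the previous case.

For $y\in U$, let $k_y$ and $b_y$ be the holomorphic sections which represent the evaluation at $y$ for the scalar products defining $K_t$ and $B_t$ respectively. Let $\chi$ be a cut-off function with compact support in $U'$, equal to $1$ near $\ov U$. Since $\wi\phi_t\leq\phi_t$, we have
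\begin{equation}\label{e:by}
|b_y(x)|_{p\phi_t}\leq|B_t(x,y)|\qquad\text{for }x\in X.
\end{equation}
By \eqref{e:far}, this is $O(p^{-\infty})$ where $\chi\neq1$. Applying \eqref{e:repro} to $\chi s$, we obtain for every $s\in H^0(X,L^p)$
$$\langle s,b_y\rangle_t=\int B_t(y,x)\chi(x)s(x)\,d\nu_t(x)+O(p^{-\infty})\|s\|_t=s(y)+O(p^{-\infty})\|s\|_t.$$
Hence $\|k_y-b_y\|_t=O(p^{-\infty})$. By \eqref{e:BM}, $|k_y-b_y|_{p\phi_t}=O(p^{-\infty})$ on $X$. We conclude using \eqref{e:by} and the equality of the two weights on $U$.
\end{proof}

\begin{proposition}\label{p:F}
We have $F(t)-F(0)=E(t)+O(p^{n-a})$ for $|t|\leq t_0$.
\end{proposition}

\begin{proof}
The derivative of $\|s\|_t^2$ with respect to $t$ is $\int g_t|s|^2_{p\phi_t}d\nu_t$, where
$$g_t:=-2pu+\frac{n\,\ddc u\wedge\omega_t^{n-1}}{\omega_t^n}\cdot$$
This function is supported by $\Lambda$, and its second term has zero $\nu_t$-integral. In particular, $\nu_t(U)$ does not depend on $t$. Let $\Gamma(t):=\log\det(\langle s_i,s_j\rangle_t)$. Differentiating the determinant and the inverse of this Gram matrix, we get
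$$\Gamma'(t)=\int g_t(x)K_t(x,x)\,d\nu_t(x),\qquad\partial_tK_t(x,y)=-\int K_t(x,x')g_t(x')K_t(x',y)\,d\nu_t(x'),$$
the second identity being for $x,y\notin U$. By Lemma \ref{l:kernel} and \eqref{e:TCZ}, the first one gives
\begin{equation}\label{e:Gamma}
\Gamma'(t)=-2p\,\langle\sigma_t,u\rangle+O(p^{n-1}).
\end{equation}
By Lemma \ref{l:kernel} and \eqref{e:far}, the second one gives $K_t-K_0=O(p^{-\infty})$ on $(X\setminus U)^2$.

Let $\Phi^t$ and $\Theta^t$ be associated with $K_t$ and $z=p^a$. Lemma \ref{l:Phi}(c), with $m=N$, shows that $\Phi^t(X\setminus U)=\Phi^0(X\setminus U)+O(1)$. Proposition \ref{p:loc} then gives $\Phi^t(X)=\Phi^0(X)+O(p^{n-a})$. By Lemma \ref{l:complete}, $\Theta^t=\Theta^0+O(p^{n-a})$. Since $\Theta^t=F(t)-\Gamma(t)$, the result follows from \eqref{e:Gamma}.
\end{proof}

We want to differentiate this estimate. Define $q_t\in\mathscr D$ by
$$q_t\,\omega_t^n=n\,du\wedge\dc u\wedge\omega_t^{n-1}.$$
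If $\omega_t=\ddc\varphi$ in a chart, then $q_t=\sum\varphi^{j\ov k}u_ju_{\ov k}$. By Stokes' formula, $\partial_t\langle\nu_t,u\rangle=-\langle\nu_t,q_t\rangle$. Hence
\begin{equation}\label{e:E2}
E''(t)=2p\,\langle\nu_t,q_t\rangle+O(p^n).
\end{equation}
The key point is that $F''$ has a lower bound of the same form, with the same constant.

\begin{proposition}\label{p:key}
Fix $p$ and $|t|<t_0$. Let $(x_1,\ldots,x_N)$ be a Fekete configuration for $\phi_t$. Then as $h\to0$
$$F(t+h)\geq F(t)-2ph\sum_iu(x_i)+ph^2\sum_iq_t(x_i)+O(|h|^3),$$
where the last constant may depend on all the data.
\end{proposition}

\begin{proof}
We only move the points $x_i$ which belong to $\Lambda$. Near each of them, choose a holomorphic frame of $L$, with norm $e^{-\varphi}$ for the weight $\phi_t$, and coordinates centered at $x_i$ such that $\varphi_{j\ov k}(0)=\delta_{jk}$. Denote by $w$ the collection of all these coordinates.

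The function $G(w):=\log|\Psi|^2_{p\phi_t}$ is, near $0$, a pluriharmonic function minus $2p$ times the sum of the functions $\varphi$. It has a maximum at $0$. Therefore
$$G(w)=F(t)-2p|w|^2+{\rm Re}\,H(w)+O(|w|^3),$$
where $H$ is a holomorphic quadratic form such that ${\rm Re}\,H(w)\leq2p|w|^2$. Replacing $w$ with $\sqrt{-1}\,w$, we also get ${\rm Re}\,H(w)\geq-2p|w|^2$. Thus
$$G(w)\geq F(t)-4p|w|^2+O(|w|^3).$$
The sum of the values of $u$ on the moved configuration is
$$\bu(w)=\sum u(x_i)+2\,{\rm Re}(\alpha\cdot w)+O(|w|^2),\qquad\text{with }|\alpha|^2=\sum q_t(x_i).$$
Now $F(t+h)\geq G(w)-2ph\,\bu(w)$ for all small $w$. It is enough to take $w=-h\ov\alpha/2$.
\end{proof}

\noindent
{\bf End of the proof of Theorem \ref{t:main}.}
For $b\geq0$, consider the following property.

\smallskip
$({\rm H}_b)$ \ For $v$ in any admissible set and $u$ in any bounded subset of $\mathscr D$, all Fekete configurations for $\phi+v$ satisfy uniformly
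$$\sum u(x_i)-\langle\nu_0,u\rangle=O(p^{n-1+b}).$$

Property $({\rm H}_1)$ is obvious. Assume $({\rm H}_b)$ and consider the continuous function
$$R(t):=F(t)-F(0)-E(t).$$
The functions $v+tu$ form an admissible set and the $q_t$ form a bounded subset of $\mathscr D$. So $({\rm H}_b)$ applies to them. Together with \eqref{e:E2} and Proposition \ref{p:key}, it gives for every $|t|<t_0$
$$\liminf_{h\to0}\frac{R(t+h)+R(t-h)-2R(t)}{h^2}\geq-2c\,p^{n+b}.$$
By Schwarz's criterion, $R(t)+c\,p^{n+b}t^2$ is convex on $[-t_0,t_0]$.

Let $(x_1,\ldots,x_N)$ be any Fekete configuration for $\phi+v$. Proposition \ref{p:key} at $t=0$ shows that
$$\xi:=-2p\Big(\sum u(x_i)-\langle\sigma_0,u\rangle\Big)$$
is the slope of a supporting line of this convex function at $0$. Using Proposition \ref{p:F}, we deduce that
$$|\xi|\,h\leq c\,p^{n-a}+c\,p^{n+b}h^2\qquad\text{for }0<h\leq t_0.$$
The choice $h=t_0p^{-(a+b)/2}$ gives
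\begin{equation}\label{e:boot}
\sum u(x_i)-\langle\sigma_0,u\rangle=O\big(p^{n-1+(b-a)/2}\big).
\end{equation}

Since $\langle\sigma_0-\nu_0,u\rangle=O(p^{n-1})$, we have shown that $({\rm H}_b)$ implies $({\rm H}_{b'})$ for $b':=\max(0,(b-a)/2)$. Starting from $b=1$, we reach $({\rm H}_0)$ in finitely many steps. So \eqref{e:boot} holds with $b=0$. For $v=0$, this says that the left hand side of \eqref{e:main} is $O(p^{n-1-\eta})$, with $\eta:=a/2$, for each $u\in\mathscr D$ and uniformly in the Fekete configuration. The Banach--Steinhaus theorem in $\mathscr D$ provides $c$ and $k$.
\hfill$\square$

\section{Fluctuations of the $\beta$-ensembles}\label{s:beta}

Assume now that $\phi$ is positive and $\beta<\infty$. We keep the notation of Section \ref{s:fekete} with $\Lambda=U=X$, so that $K_t=B_t$. The number $a$ is the one associated with $\beta$. Write $dV=e^{-f_t}\omega_t^n/n!$. Let $\E_t$ and $\Var_t$ refer to the $\beta$-ensemble with weight $\phi_t$ and volume form $dV$. Define
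$$F_\beta(t):=\frac1\beta\log\int_{X^N}|\Psi|^{2\beta}_{p\phi_t}dV^{\otimes N},\qquad\sigma_t^\beta:=\sigma_t+\frac{p^{n-1}}{2\beta}\,\ddc f_t\wedge\frac{\omega_t^{n-1}}{(n-1)!},$$
and $E_\beta(t):=-2p\int_0^t\langle\sigma^\beta_{t'},u\rangle dt'$. The function $E_\beta$ satisfies \eqref{e:E2}, and we have
\begin{equation}\label{e:cumulants}
F_\beta'(t)=-2p\,\E_t\bu,\qquad F_\beta''(t)=4\beta p^2\Var_t\bu.
\end{equation}

\begin{proposition}\label{p:Fbeta}
We have $F_\beta(t)-F_\beta(0)=E_\beta(t)+O(p^{n-a\kappa})$ for $|t|\leq t_0$.
\end{proposition}

\begin{proof}
For a positive weight $\psi$, let $\nu_\psi:=p^n(\theta+\ddc\psi)^n/n!$, and let $\Gamma[\psi]$ be the logarithm of the Gram determinant of $(s_i)$ for $|\cdot|_{p\psi}$ and $\nu_\psi$. The weights $\psi_t:=\phi_t+f_t/(2\beta p)$ form a bounded family for $p$ large. Since $\nu_{\psi_t}=(1+O(1/p))\nu_t$, we have
$$|\Psi|^{2\beta}_{p\phi_t}dV^{\otimes N}=p^{-nN}e^{O(p^{n-1})}\,|\Psi|^{2\beta}_{p\psi_t}\,d\nu_{\psi_t}^{\otimes N}.$$
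Theorem \ref{t:free}, applied to $\psi_t$, shows that $F_\beta(t)-\Gamma[\psi_t]$ is independent of $t$ up to $O(p^{n-a\kappa})$. Applying \eqref{e:Gamma} in the direction $f_t$, on an interval of length $1/(2\beta p)$, we get
$$\Gamma[\psi_t]=\Gamma[\phi_t]-\beta^{-1}\langle\nu_t,f_t\rangle+O(p^{n-1}).$$
Finally, $\langle\nu_t,\partial_tf_t\rangle=0$ because the mass of $\nu_t$ is constant. So by Stokes' formula
$$\partial_t\langle\nu_t,f_t\rangle=p^n\int u\,\ddc f_t\wedge\frac{\omega_t^{n-1}}{(n-1)!}\cdot$$
We conclude by applying \eqref{e:Gamma} to $\Gamma[\phi_t]=\Gamma(t)$.
\end{proof}

Put $\bq_t:=\sum_iq_t(x_i)$. The first estimate below replaces Proposition \ref{p:key}. It is an inequality of Cram\'er--Rao type. The use of $L^2$-methods to bound fluctuations from above when $\beta\leq1$, as in the second estimate, goes back to Berman \cite{Berman3}.

\begin{proposition}\label{p:var}
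For all $\beta$, we have
$$\Var_t\bu\geq\frac{\E_t\bq_t}{2\beta p}-c\,p^{n-2}.$$
If $\beta\leq1$, we also have
$$\Var_t\bu\leq\frac{\E_t\bq_t}{2\beta p}+c\,p^{n-2}.$$
\end{proposition}

\begin{proof}
We use product charts on $X^N$, with coordinates $w_j$, and holomorphic frames of $L$ of norm $e^{-\varphi}$. Put $\widehat\varphi:=\sum_i\varphi(x_i)$.

For the first estimate, it is enough to treat the probability measure proportional to $(|\Psi|^2_{p\phi_t}+\epsilon)^\beta dV^{\otimes N}$, with a constant independent of $\epsilon$, and to let $\epsilon\to0$. Write its local density as $e^{-W}$. Since $\log(|\Psi|^2+\epsilon e^{2p\widehat\varphi})$ is p.s.h., we have the inequality of Hermitian matrices
\begin{equation}\label{e:W}
(W_{j\ov k})\leq(2\beta p+c)(\widehat\varphi_{j\ov k}).
\end{equation}
The divergence of a smooth $(1,0)$-vector field $V$ on $X^N$ is the function $\delta V:=\sum(\partial_jV^j-W_jV^j)$. It satisfies $\E[g\,\delta V]=-\E[Vg]$ for every smooth function $g$.

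Take $V^j:=\sum\widehat\varphi^{\,j\ov k}\bu_{\ov k}$. Then $V\bu=\sum\widehat\varphi_{j\ov k}V^j\ov{V^k}=\bq_t$. Consider also the global vector field $V':=\sum\ov{V^k}(\partial_{\ov k}V^j)\partial_j$. A direct computation gives
$$\ov V(\delta V)=\delta V'-\sum W_{j\ov k}V^j\ov{V^k}-\sum\partial_{\ov k}V^j\,\partial_j\ov{V^k}.$$
The component of $V$ along the $i$-th factor of $X^N$ depends only on $x_i$. So the last sum is $O(N)$. As $\E[\delta V']=0$, we deduce from \eqref{e:W} that
$$\E|\delta V|^2=-\E\big[\ov V(\delta V)\big]\leq2\beta p\,\E\bq_t+cN.$$
Therefore
$$0\leq\E\Big|\bu-\E\bu+\frac{\delta V}{2\beta p}\Big|^2\leq\Var\bu-\frac{\E\bq_t}{\beta p}+\frac{\E\bq_t}{2\beta p}+c\,p^{n-2}.$$
This is the first estimate.

Assume now $\beta\leq1$. On sections $s$ of $(L^p)^{\boxtimes N}$, consider the norm
$$\|s\|^2:=\int_{X^N}|s|^2_{p\phi_t}|\Psi|_{p\phi_t}^{2\beta-2}dV^{\otimes N}.$$
It comes from a singular metric on $(L^p)^{\boxtimes N}\otimes K_{X^N}^*$. This metric is locally $e^{-W'}$, where $W'$ is the sum of $2\beta p\widehat\varphi$, of the p.s.h.\ function $(1-\beta)\log|\Psi|^2$, and of a smooth term due to $dV$. So $(W'_{j\ov k})\geq(2\beta p-c)(\widehat\varphi_{j\ov k})$. By the H\"ormander--Demailly estimate \cite{Demailly1}, the equation $\dbar s=\Psi\,\dbar\bu$ has a solution such that
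$$\|s\|^2\leq\frac1{2\beta p-c}\int_{X^N}\bq_t\,|\Psi|^{2\beta}_{p\phi_t}dV^{\otimes N}.$$
The norm is invariant under permutations of the factors and $\Psi\,\dbar\bu$ is antisymmetric. So we can assume that $s$ is antisymmetric. Then $\bu\Psi-s$ is an antisymmetric holomorphic section, that is, an element of the line $\bigwedge^NH^0(X,L^p)=\C\Psi$. Hence $s=(\bu-C)\Psi$ for a constant $C$, and
$$\Var_t\bu\leq\E_t|\bu-C|^2\leq\frac{\E_t\bq_t}{2\beta p-c}\cdot$$
Since $\bq_t=O(p^n)$, the second estimate follows.
\end{proof}

\noindent
{\bf End of the proof of Theorem \ref{t:beta}.}
Consider Property $({\rm H}_b)$ with $\sum u(x_i)$ replaced by $\E_0\bu$. It is obvious for $b=1$. If it holds for some $b\geq0$, then \eqref{e:cumulants} and Proposition \ref{p:var} show that $R:=F_\beta-F_\beta(0)-E_\beta$ satisfies $R''\geq-c\,p^{n+b}$. We also have $R=O(p^{n-a\kappa})$ by Proposition \ref{p:Fbeta}, and $R'(0)=-2p(\E_0\bu-\langle\sigma_0^\beta,u\rangle)$. So the induction at the end of Section \ref{s:fekete} applies with $a\kappa$ in place of $a$. As its conclusion is uniform on admissible sets, we get
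\begin{equation}\label{e:mean}
\E_t\bu=\langle\sigma_t^\beta,u\rangle+O(p^{n-1-\eta}),\qquad\E_t\bq_t=\langle\nu_t,q_t\rangle+O(p^{n-1}),
\end{equation}
with $\eta:=a\kappa/2$.

Take now $v=0$. The derivative of $\log\E\,e^{\lambda\bu}$ with respect to $\lambda$ is $\E_t\bu$, where $t=-\lambda/(2\beta p)$. For bounded $\lambda$, Taylor's formula gives
$$\langle\sigma_t^\beta,u\rangle=m_p(u)-t\langle\nu_0,q_0\rangle+O(p^{n-2})=m_p(u)+\lambda\,\Sigma(u)\,p^{n-1}+O(p^{n-2}).$$
Using \eqref{e:mean} and integrating in $\lambda$, we obtain \eqref{e:szego}. When $n=1$, it implies that the Laplace transform of $\bu-\E\bu$ converges to $\exp(\lambda^2\Sigma(u)/2)$. This gives the convergence in law.

Finally, let $\beta\leq1$ and let $n$ be arbitrary. Proposition \ref{p:var} and \eqref{e:mean} give
$$p^{1-n}\Var_t\bu=\Sigma(u)+O(|t|+p^{-1}).$$
The function $\log\E\exp\big(\lambda p^{-(n-1)/2}(\bu-\E\bu)\big)$ and its first derivative vanish at $\lambda=0$. Its second derivative is $p^{1-n}\Var_t\bu$, where $t=-\lambda p^{-(n+1)/2}/(2\beta)$. So this function converges to $\lambda^2\Sigma(u)/2$ for every real $\lambda$, and the theorem is proved.
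\hfill$\square$

\begin{remark}\rm
For positive weights, the term of order $p^{n+1}$ in $E$ is the Monge--Amp\`ere energy which appears in \cite{BB}. The term of order $p^n$ is a positive multiple of Mabuchi's $K$-energy, up to a multiple of the previous energy. So Proposition \ref{p:F} shows that maximal Vandermonde determinants quantize the $K$-energy, as Gram determinants do in Donaldson's work \cite{Donaldson}. The function $q_t$ is the right hand side of the geodesic equation in the space of K\"ahler potentials, and Proposition \ref{p:key} can be viewed as a discrete counterpart of the geodesic convexity of the $K$-energy.
\end{remark}

\begin{remark}\rm
We have not tried to optimize $\eta$, and the method does not give the value of $c_n$. It also leaves open the form of the correction on the boundary of the bulk, and the central limit theorem when $n\geq2$ and $\beta>1$.
\end{remark}

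\end{document}
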